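\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\Cov}{{\rm Cov}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{{\rm i}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sT}{\mathsf{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{Decoupling of normal modes\\ in one-dimensional lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nonlinear fluctuating hydrodynamics rests on the hypothesis that normal modes with different velocities decouple. We prove this for every two-component exclusion process with nearest-neighbour exchanges, local rates and a product stationary measure: under KPZ scaling, the two height functions are asymptotically independent as space-time processes. The asymmetry is fixed, and neither integrability nor attractiveness is assumed. The main tool is a bound showing that information travels no faster than sound. For any number of components, we prove that the off-diagonal two-point functions are square summable over space and time up to a logarithm, and that modes with spatially mixing scaling limits are independent. The last result, and weak decay of the off-diagonal terms, also hold for Gibbs states and for the AHR model. As an application, the multi-species ASEP converges to independent directed landscapes.
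\end{abstract}

\section{Introduction and main results}

A one-dimensional lattice gas with $n$ conserved quantities has $n$ normal modes. Modes that travel at different velocities are expected to evolve independently at large times. This paper proves such a decoupling for general classes of lattice gases. Section~\ref{s:motivation} recalls the prediction, Section~\ref{s:results} states the general results, and Section~\ref{s:resultsASEP} treats the multi-species asymmetric simple exclusion process (ASEP).

\subsection{Motivation: The decoupling hypothesis}\label{s:motivation}

Nonlinear fluctuating hydrodynamics (NLFH)~\cite{FSS13,Spo14} describes the heights of the normal modes by coupled KPZ equations,
\[
\partial_t h_\alpha=-v_\alpha\partial_x h_\alpha+\sum_{\beta,\gamma}G^\alpha_{\beta,\gamma}\,\partial_xh_\beta\,\partial_xh_\gamma+\text{diffusion}+\text{noise}.
\]
Its predictions are obtained in two steps. First, if the velocities $v_\alpha$ are distinct, the modes are treated as independent and their two-point function as a diagonal matrix. Second, each mode is assigned to a universality class. For $G^\alpha_{\alpha,\alpha}\neq0$ this is the KPZ class, with spatial scale $t^{2/3}$. The other superdiffusive classes have scales between $t^{3/5}$ and $t^{2/3}$~\cite{PSSS15}.

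Ferrari and Gernholt~\cite{FG25} justified the first step for the two-species totally asymmetric process (TASEP), and proved the decay of the off-diagonal terms also for ASEP. In these models each mode is itself a single-species exclusion process, so all cross couplings $G^\alpha_{\beta,\gamma}$ vanish. In a generic lattice gas the cross couplings are present, no mode is Markovian, and there are neither exact formulas nor monotone couplings. Our subject is the first step in this generic situation.

\subsection{Model formulation and results for lattice gases}\label{s:results}

\paragraph{Model and notation.}
The gas has finitely many lanes. A \emph{cell} $(j,i)$ consists of a site $j\in\Z$ and a lane $i$, and holds at most one particle. There are $n$ particle types, each confined to one lane, and $\eta_\alpha(j)\in\{0,1\}$ indicates a particle of type $\alpha$ at site $j$. For a configuration $\sigma$ and a bond $b=(j,i)$, let $\sigma^b$ be obtained by exchanging the contents of $(j,i)$ and $(j+1,i)$. The generator is
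\[
Lf=\sum_b c_b\nabla_bf,\qquad \nabla_bf(\sigma)=f(\sigma^b)-f(\sigma),
\]
and $P_t=e^{tL}$. The rates are translation-invariant, and $c_{(j,i)}$ depends only on the sites in $[j-r,j+r]$ for some integer $r\ge1$. We require $c_b(\sigma)+c_b(\sigma^b)>0$ whenever $\sigma^b\ne\sigma$, which allows totally asymmetric rates.

We run the process $(\sigma_t)_{t\in\R}$ in a translation-invariant stationary measure $\mu$ of one of the following two kinds.
\begin{itemize}
\item[(P)] \emph{Product measure.} The cells are independent, and every admissible content of a cell has positive probability.
\item[(R)] \emph{Regenerative measure.} Every word, that is, every configuration on a finite interval, has positive probability. The strong mixing coefficients of $\mu$ decay exponentially. There is a word $\mathsf w$ such that, given that $\mathsf w$ occurs at a fixed place, the configurations to its left and right are independent.
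\end{itemize}
Clearly (P) implies (R). Condition (P) holds if neighbouring types $a,a'$ are exchanged at any rates with $c(a,a')-c(a',a)=E_a-E_{a'}$ for some constants $E_a$. This includes the ABC model of~\cite{CGMO25} at fixed asymmetry. It also holds for the multi-lane models of~\cite{PSSS15,PSS15}. Condition (R) holds for finite-range Gibbs measures, and for the matrix product states of the AHR model studied in~\cite{FSS13}; see Appendix~\ref{s:AHR}.

Let $\rho_\alpha=\E[\eta_\alpha(0)]$, and let $\mathcal J_\alpha(j)=\sum_i c_{(j,i)}\nabla_{(j,i)}\eta_\alpha(j+1)$ be the current from $j$ to $j+1$. Define the matrices $C$ and $A$ by
\[
C_{\alpha,\beta}=\sum_j\Cov(\eta_\alpha(0),\eta_\beta(j)),\qquad (AC)_{\alpha,\beta}=\sum_j\Cov(\mathcal J_\alpha(0),\eta_\beta(j)).
\]
In the examples above, $A$ is the Jacobian of the mean current with respect to the densities, and $AC=CA^{\rm T}$~\cite{FSS13,GS11}. As in NLFH, we assume throughout that there is a matrix $R$ with
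\[
RAR^{-1}={\rm diag}(v_1,\dots,v_n),\qquad RCR^{\rm T}=1,\qquad v_1<\dots<v_n.
\]
The normal modes are $\xi=R(\eta-\rho)$, and their two-point function is
\[
S^\#_{\alpha,\beta}(j,t)=\E[\xi_\alpha(j,t)\xi_\beta(0,0)].
\]
The height $h_\alpha(0,t)$ is the centred net amount of $\xi_\alpha$ carried from $0$ to $1$ up to time $t$. It is extended by $h_\alpha(j-1,t)-h_\alpha(j,t)=\xi_\alpha(j,t)$. Real spatial arguments are rounded down. Given scales $\ell_\alpha=\ell_\alpha(T)\to\infty$, set
\begin{equation}\label{e:scaling}
\hh_\alpha(w,\tau)=\ell_\alpha^{-1/2}\,h_\alpha(v_\alpha\tau T+w\ell_\alpha,\tau T),\qquad w\in\R,\ \tau\ge0.
\end{equation}
KPZ scaling corresponds to $\ell_\alpha=T^{2/3}$. A \emph{test function} is a bounded Lipschitz function of finitely many values of a field. We call a collection of the fields $\hh_\alpha$ \emph{asymptotically independent} if, for all test functions $F_\alpha$,
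\[
\lim_{T\to\infty}\Big(\E\Big[\prod_\alpha F_\alpha(\hh_\alpha)\Big]-\prod_\alpha\E[F_\alpha(\hh_\alpha)]\Big)=0.
\]

\paragraph{Main results and key techniques.}
Our main theorem is the following.

\begin{thm}\label{t:main}
Assume {\rm(P)} and $n\geq 2$. Let $T^\theta\le\ell_1,\ell_n\le T^{3/4}$ for some $\theta>\frac9{16}$. Then $\hh_1$ and $\hh_n$ are asymptotically independent. In particular, the two modes of every two-component gas satisfying {\rm(P)} are asymptotically independent under KPZ scaling.
\end{thm}

Since $\frac9{16}<\frac35$, the theorem covers the scales of all superdiffusive classes of NLFH. It is proven in Section~\ref{s:two}. The key input is that an observable depends on the past only through the cone bounded by the two extreme characteristics. Below, $\|\cdot\|$ is the $L^2$ norm, and $K,\kappa$ are positive constants that may change from line to line.

\begin{thm}[Sound cone]\label{t:cone}
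Assume {\rm(P)}. Let $t,u>0$, and let $g\in L^2(\mu)$ depend only on the sites $j\ge x$. Then
\[
\big\|P_tg-\E\big[P_tg\,\big|\,\text{\rm sites } j\ge x-v_nt-u\big]\big\|\le e^{-\kappa\min\{u,\,u^4/t^3\}}\|g\|,
\]
where $\kappa$ depends only on the rates and on $\mu$. If $g$ depends only on the sites $j\le x$, the same bound holds with the sites $j\le x-v_1t+u$.
\end{thm}

The usual bound on the speed of propagation involves the largest jump rate. Here the speeds are the hydrodynamic ones, and the estimate holds in operator norm. To prove it in Section~\ref{s:cone}, we expand $P_tg$ in products of one-cell functions and follow the leftmost factor. Dissipation keeps this factor away from the others, and an isolated factor moves according to the matrix $A$.

For the two-point function, the number of components is arbitrary.

\begin{thm}\label{t:S}
Let $\alpha\ne\beta$.
\begin{itemize}
\item[\rm(a)] Under {\rm(R)}, for every smooth $\phi$ with compact support,
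\[
\lim_{\ell\to\infty}\ \sup_{t\in\R,\ y\in\Z}\Big|\sum_j\phi(j/\ell)\,S^\#_{\alpha,\beta}(y+j,t)\Big|=0.
\]
\item[\rm(b)] Under {\rm(P)}, for all $T\ge2$,
\[
\int_0^T\sum_jS^\#_{\alpha,\beta}(j,t)^2\,dt\le K\log T,\qquad\text{whereas}\qquad\int_0^T\sum_jS^\#_{\alpha,\alpha}(j,t)^2\,dt\ge\kappa T^{1/4}.
\]
\end{itemize}
\end{thm}

With $\ell=t^{2/3}$ and $y=\lfloor vt\rfloor$, part (a) is the weak decay obtained in~\cite{FG25} for the two-species ASEP. Part (b) involves no spatial smoothing. It shows that the mean square of $T^{2/3}S^\#_{\alpha,\beta}(j,t)$ over $t\le T$ and any window of width $T^{2/3}$ is $O(T^{-1/3}\log T)$. Both parts are proven in Section~\ref{s:S}.

A different argument reaches the inner modes and non-product measures. For a field $\fg(w,\tau;w',\tau')$, let $\sT_a\fg$ be its translate by $a$ in both $w$ and $w'$. Call $\fg$ \emph{mixing} if $\Cov(F(\fg),F(\sT_a\fg))\to0$ as $|a|\to\infty$, for all test functions $F$.

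\begin{thm}\label{t:mixing}
Assume {\rm(R)}.
\begin{itemize}
\item[\rm(a)] Let all $\ell_\beta$ be equal. Fix $\alpha$ and times $\tau_\beta\geq0$. The profiles $\hh_\beta(\cdot,\tau_\beta)-\hh_\beta(0,\tau_\beta)$, $\beta\ne\alpha$, and the entire space-time field $\hh_\alpha$ are asymptotically independent.
\item[\rm(b)] Let the $\ell_\alpha$ be arbitrary. Suppose that for each $\alpha$ the increments $\hh_\alpha(w',\tau')-\hh_\alpha(w,\tau)$ converge in finite-dimensional distributions to a mixing field. Then $\hh_1,\dots,\hh_n$ are asymptotically independent.
\end{itemize}
\end{thm}

By (a), the evolution of one mode is asymptotically unaffected by the initial profiles of the others. By (b), convergence of each mode to a stationary KPZ fixed point implies joint convergence to independent ones. The proof is in Section~\ref{s:many}.

\subsection{Results for the multi-species ASEP}\label{s:resultsASEP}

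Fix $q\in[0,1)$, and let particles jump right at rate $1/(1-q)$ and left at rate $q/(1-q)$. All initial conditions evolve under the basic coupling. Here we use the customary height function, which has slope $1-2\eta$ and increases by $2$ at a jump to the right. Let $H(y,s;j,t)$ be the height at $(j,t)$ when the profile at time $s$ is $|\cdot-y|$.

Take distinct densities $\varrho_1,\dots,\varrho_n\in(0,1)$, and set $v_\alpha=1-2\varrho_\alpha$ and $\chi_\alpha=\varrho_\alpha(1-\varrho_\alpha)$. Define
\[
H_\alpha(y,s;j,t)=\frac{2\chi_\alpha(t-s)+v_\alpha(j-y)-H(y,s;j,t)}{2\chi_\alpha^{2/3}T^{1/3}},
\]
\[
p_\alpha(w,\tau)=\big(v_\alpha\tau T+2\chi_\alpha^{1/3}wT^{2/3},\,\tau T\big),\qquad
\cL^T_\alpha(w,\tau;w',\tau')=H_\alpha\big(p_\alpha(w,\tau);p_\alpha(w',\tau')\big).
\]
The \emph{$\alpha$-rescaling} of a height function $h$ is $(2\chi_\alpha t+v_\alpha j-h(j,t))/(2\chi_\alpha^{2/3}T^{1/3})$, evaluated at $(j,t)=p_\alpha(w,\tau)$.

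\begin{thm}\label{t:ASEP}
In the sense of finite-dimensional distributions, the following hold.
\begin{itemize}
\item[\rm(a)] $(\cL^T_1,\dots,\cL^T_n)$ converges to independent directed landscapes $(\cL_1,\dots,\cL_n)$.
\item[\rm(b)] Take $n$ initial profiles, independent of the clocks. Suppose that their $\alpha$-rescalings $f^T_\alpha$ converge jointly in law, locally uniformly, to continuous functions $f_\alpha$, and that $\sup_wf^T_\alpha(w)/(1+|w|)$ is tight. Then the rescaled heights converge jointly to $\sup_y\{f_\alpha(y)+\cL_\alpha(y,0;w,\tau)\}$, with $(\cL_\alpha)$ independent of $(f_\alpha)$.
\item[\rm(c)] The stationary $n$-species ASEP with cumulative densities $\varrho_\alpha$ converges to $n$ independent stationary KPZ fixed points.
\end{itemize}
\end{thm}

This settles the decoupling of heights for ASEP, which was left open in~\cite{FG25}. The proof is in Section~\ref{s:ASEP}.

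\paragraph{Related work.}
Besides~\cite{FG25}, decoupling at fixed asymmetry was shown in~\cite{CGHSU22}, by exact formulas, for an integrable AHR model with special initial data. For ASEP it was shown in~\cite{ACH24a} under a double limit, with densities at distance of order $t^{-1/3}$. For weakly asymmetric rates, convergence to uncoupled stochastic equations is proven in~\cite{CCGO26,CGMO25,DS26}. We know of no earlier result on the KPZ time scale for non-integrable gases at fixed asymmetry.

Several ingredients are classical. Slow decorrelation along characteristics goes back to~\cite{Fer08,CFP12}. It is combined with the localisation of geodesics or backwards paths in~\cite{FN15,FG25}; Theorem~\ref{t:cone} takes the place of that localisation. The bound $s^{3/2}$ in Lemma~\ref{l:W} is of a known type~\cite{LQSY04,GJS17}, and Appendix~\ref{s:BG} proves a Boltzmann--Gibbs principle in the spirit of~\cite{BR84,Doy22}. Theorem~\ref{t:cone} is an analogue of the Lieb--Robinson bound~\cite{LR72}. Its proof uses exponential weights as in~\cite{Dav92}, applied to a quantity familiar from operator spreading~\cite{NVH18}. The induction in Section~\ref{s:many} is Furstenberg's argument for weakly mixing systems~\cite{Fur77}.

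\begin{remark}
We do not prove the second step of NLFH. Except for ASEP, we neither identify the limit of a single mode nor show that \eqref{e:scaling} is tight. Theorems~\ref{t:main}--\ref{t:S} and Theorem~\ref{t:mixing}(a) need no such information. For the inner modes of a gas with $n\ge3$, and under (R) alone, independence of the full space-time fields remains conditional on the hypothesis of Theorem~\ref{t:mixing}(b).
\end{remark}

\paragraph{Outline.}
Section~\ref{s:current} bounds the current across a characteristic line. Section~\ref{s:cone} establishes the sound cone. Section~\ref{s:decoupling} proves the three decoupling theorems, and Section~\ref{s:S} treats the two-point function. The appendices deal with regenerative measures.

\section{Current fluctuations along characteristic lines}\label{s:current}

Let $U_z$, $z\in\Z\times\R$, be the space-time shift acting on random variables, and write $U_j=U_{(j,0)}$. The heights satisfy $U_zh_\alpha(z')=h_\alpha(z+z')-h_\alpha(z)$. Hence $U_zh_\alpha(z')-h_\alpha(z')=U_{z'}h_\alpha(z)-h_\alpha(z)$, and
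\begin{equation}\label{e:cocycle}
\|U_zh_\alpha(z')-h_\alpha(z')\|\le2\|h_\alpha(z)\|\qquad\text{for all }z'.
\end{equation}
The next proposition shows that the right hand side is small if $z$ points along the characteristic.

\begin{prop}\label{p:slow}
Under {\rm(P)}, $\|h_\alpha(v_\alpha s,s)\|^2\le Ks^{3/4}$ for $s\ge1$. Under {\rm(R)}, $\|h_\alpha(v_\alpha s,s)\|^2=o(s)$ as $s\to\infty$.
\end{prop}

We prove the first statement below and the second in Appendix~\ref{s:BG}.

\subsection{Fourier representation}

In this subsection we assume only (R). Consider centred observables $X,Y$ that depend on a bounded space-time region and have all moments finite. For $k\in[-\pi,\pi]$, put
\[
\langle X,Y\rangle_k=\sum_je^{\ii kj}\,\E[U_jX\cdot\overline Y],\qquad\|X\|_k^2=\langle X,X\rangle_k .
\]
The sum converges absolutely, by mixing and the finite speed of propagation in the graphical construction. We have
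\[
\|X\|_k=\lim_{N\to\infty}\Big\|N^{-1/2}\sum_{j=1}^Ne^{\ii kj}U_jX\Big\|,\qquad\|X\|^2=\frac1{2\pi}\int_{-\pi}^\pi\|X\|_k^2\,dk.
\]
Identities involving $k$ are understood modulo null vectors of $\|\cdot\|_k$. For instance, $U_jX=e^{-\ii kj}X$.

Let $J=R(\mathcal J-\E\mathcal J)$ and $W_\alpha=J_\alpha(0)-\frac12v_\alpha(\xi_\alpha(0)+\xi_\alpha(1))$. By the choice of $R$,
\begin{equation}\label{e:orth}
\sum_j\E[J_\alpha(0)\xi_\beta(j)]=v_\alpha\delta_{\alpha,\beta},\qquad\sum_j\E[W_\alpha\,\xi_\beta(j)]=0.
\end{equation}
The centred current through $(j,j+1)$ is $J_\alpha(j)\,dt+dM_\alpha(j,t)$. The martingales $M_\alpha(j,\cdot)$ are orthogonal for different $j$ and have variance at most $Kt$. With $\omega_\alpha=v_\alpha\sin k$, the conservation law therefore reads
\[
d\xi_\alpha(0,t)=\ii\omega_\alpha\xi_\alpha(0,t)\,dt+(e^{\ii k}-1)\big(W_\alpha(\sigma_t)\,dt+dM_\alpha(0,t)\big).
\]
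For fixed $k$, $\omega\in\R$ and $s\ge1$, define the seminorm
\[
\cI(f)=\Big\|\int_0^se^{-\ii\omega t}f(\sigma_t)\,dt\Big\|_k\le s\|f\|_k .
\]
Integrating the conservation law against $e^{-\ii\omega t}$ gives
\begin{equation}\label{e:duhamel}
\Big\|\Big[e^{-\ii\omega t}\xi_\alpha(0,t)\Big]_0^s+\ii(\omega-\omega_\alpha)\int_0^se^{-\ii\omega t}\xi_\alpha(0,t)\,dt\Big\|_k\le|k|\big(\cI(W_\alpha)+K\sqrt s\big).
\end{equation}
For $x=\lfloor v_\alpha s\rfloor$ we have $(e^{\ii k}-1)h_\alpha(x,s)=e^{-\ii kx}\xi_\alpha(0,s)-\xi_\alpha(0,0)$ and $|kx-\omega_\alpha s|\le|k|+K|k|^3s$. Taking $\omega=\omega_\alpha$, we obtain
\begin{equation}\label{e:hk}
\|h_\alpha(x,s)\|_k\le K\min\big\{|k|^{-1},\ \cI(W_\alpha)+\sqrt s+k^2s\big\}.
\end{equation}

By stationarity, $\cE(f):=-{\rm Re}\,\E[\bar fLf]=\frac12\sum_b\E[c_b|\nabla_bf|^2]$. We use the following form of the Kipnis--Varadhan estimate~\cite{KLO12}.

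\begin{lem}\label{l:KV}
If $|\E[V\bar f]|\le B\,\cE(f)^{1/2}$ for all local $f$, then $\|\int_0^se^{-\ii\omega t}V(\sigma_t)\,dt\|\le5B\sqrt s$.
\end{lem}

\begin{proof}
Let $g=(s^{-1}+\ii\omega-L)^{-1}V$. Local functions form a core for $L$~\cite{Lig85}, so $s^{-1}\|g\|^2+\cE(g)={\rm Re}\,\E[V\bar g]\le B\cE(g)^{1/2}$. Thus $\cE(g)\le B^2$ and $\|g\|^2\le B^2s$. By Dynkin's formula, the integral equals $s^{-1}\int_0^se^{-\ii\omega t}g(\sigma_t)\,dt-[e^{-\ii\omega t}g(\sigma_t)]_0^s$ plus a martingale with second moment $2s\cE(g)$.
\end{proof}

\subsection{Product measures}

Assume (P). Every exchange preserves $\mu$, so $\nabla_b$ is self-adjoint and
\begin{equation}\label{e:elliptic}
\E[c_b|\nabla_bf|^2]=\tfrac12\E\big[(c_b(\sigma)+c_b(\sigma^b))|\nabla_bf|^2\big]\ge\kappa\|\nabla_bf\|^2.
\end{equation}
Applying Lemma~\ref{l:KV} to $V=N^{-1/2}\sum_{j=1}^Ne^{\ii kj}U_j\nabla_bf$ gives
\begin{equation}\label{e:grad}
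\cI(\nabla_bf)\le K\sqrt s\,\|f\|\qquad\text{for all local }f\text{ and all bonds }b.
\end{equation}

For each lane, fix a real orthonormal basis of the centred functions of one cell. A \emph{monomial} is a product of such functions over finitely many distinct cells, and its \emph{degree} is the number of factors. The monomials form an orthonormal basis of $L^2(\mu)$, and exchanges permute them. Those of degree one at site $j$ span the same space as the orthonormal functions $\xi_1(j),\dots,\xi_n(j)$.

\begin{lem}\label{l:W}
Uniformly in $k$, $\omega$ and $s\ge1$, we have $\cI(W_\alpha)^2\le K\min\{s^{3/2},\,s/|k|\}$.
\end{lem}

\begin{proof}
By \eqref{e:orth}, the part of $W_\alpha$ of degree one is a finite sum of terms $\nabla_bf$, which are covered by \eqref{e:grad}. It remains to treat a fixed monomial $\pi$ of degree at least two. Write $\pi=\pi'\varphi$, where $\varphi$ is one of its rightmost factors, and put $\pi_y=\pi'\,U_y\varphi$ for $y\ge0$. We claim that for finitely supported $(a_y)$ and $\zeta\in\{1,e^{\ii k}\}$,
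\begin{equation}\label{e:move}
\cI\Big(\sum_{y\ge0}a_y(\zeta\pi_{y+1}-\pi_y)\Big)^2\le Ks\sum_y|a_y|^2.
\end{equation}
For $\zeta=1$, let $b$ be the bond to the right of the cell of $\varphi$. Then $\pi_{y+1}-\pi_y=e^{-\ii ky}\nabla_b(U_{-y}\pi_y)$. The monomials $U_{-y}\pi_y$ are distinct, so \eqref{e:grad} applies.

For $\zeta=e^{\ii k}$, we have $\zeta\pi_{y+1}-\pi_y=(U_{-1}\pi'-\pi')\,U_y\varphi$. Moving the factors of $\pi'$ one step left, leftmost first, writes $U_{-1}\pi'-\pi'$ as a finite sum $\sum_b\nabla_b\pi'_b$ with monomials $\pi_b'$. None of these bonds touches the cell of $U_y\varphi$. So \eqref{e:grad} applies with $f=\pi'_b\sum_ya_yU_y\varphi$, and \eqref{e:move} follows.

The $\pi_y$ have different diameters, hence are orthonormal for $\langle\cdot,\cdot\rangle_k$. For an integer $a\geq1$,
\[
\pi=\frac1a\sum_{y<a}\pi_y-\sum_{y<a}\Big(1-\frac{y+1}a\Big)(\pi_{y+1}-\pi_y).
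\]
Thus $\cI(\pi)\le s/\sqrt a+K\sqrt{sa}$, and $a=\lceil\sqrt s\,\rceil$ gives the first bound. By \eqref{e:move}, both $\cI(\pi_a-\pi)$ and $\cI(e^{\ii ka}\pi_a-\pi)$ are at most $K\sqrt{sa}$. Hence so is $|e^{\ii ka}-1|\,\cI(\pi)$. There is an $a\le K/|k|$ with $|e^{\ii ka}-1|\ge1$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:slow} under {\rm(P)}]
By \eqref{e:hk} and Lemma~\ref{l:W}, $\|h_\alpha(v_\alpha s,s)\|_k^2$ is at most $Ks^{3/2}$ for $|k|\le s^{-3/4}$, and at most $Kk^{-2}$ for all $k$. Integrate over $k$.
\end{proof}

\section{The sound cone}\label{s:cone}

In this section we assume (P) and prove Theorem~\ref{t:cone}. Call a continuous function \emph{regular} if its maximal change under a modification at site $j$ decays faster than exponentially in $|j|$. By the finite speed of propagation, $P_tg$ is regular for local $g$, locally uniformly in $t$. For regular functions the formulas for $L$ and $\cE$ hold, and all series below converge.

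Let $\Pi_x$ be the conditional expectation given the sites $j\ge x$, and let $I_x=[x-2r,x+2r]\cap\Z$. Expand a real regular function in monomials, $g=\sum_\pi\hat g(\pi)\pi$, and define:
\begin{itemize}
\item $p_x$, the sum of $\hat g(\pi)^2$ over the monomials whose leftmost site is $x$;
\item $m_x$, the sum of $\hat g(\pi)^2$ over the monomials with no factor to the left of $I_x$ and at least two factors in $I_x$;
\item $D_x=\sum_i\|\nabla_{(x,i)}g\|^2$.
\end{itemize}
Then $\|(1-\Pi_x)g\|^2=\sum_{y<x}p_y$.

\subsection{The flux through a site}

\begin{lem}\label{l:flux}
For every regular $g$ and every $x\in\Z$,
\[
2\,\E\big[(1-\Pi_x)g\cdot Lg\big]\le v_np_x+K\Big(\sum_{y\in I_x}p_y\Big)^{1/2}\Big(m_x+\sum_{y\in I_x}D_y\Big)^{1/2}-\kappa\sum_{y\le x-2}D_y.
\]
\end{lem}

\begin{proof}
\emph{Step 1: reduction to $I_x$.} Let $b=(j,i)$. The function $c_b\nabla_b\Pi_xg$ vanishes if $j\le x-2$. If $j\ge x+r$, it depends only on the sites $\ge x$, and is thus orthogonal to $(1-\Pi_x)g$. Let $L_x$ be the part of $L$ with $x-1\le j<x+r$. It involves only sites in $I_x$, and
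\[
\E[(1-\Pi_x)g\cdot Lg]=\E[(1-\Pi_x)g\cdot L_x\Pi_xg]-\cE((1-\Pi_x)g).
\]
In the first term, $g$ can be replaced by $G=\Pi_{x-2r}g$. In the Dirichlet form, we drop the bonds with $j\ge x$. For $j\le x-2$ we use $\nabla_b(1-\Pi_x)g=\nabla_bg$ and \eqref{e:elliptic}. For $j=x-1$, the projection $\Pi_{x-2r}$ commutes with $\sqrt{c_b}\,\nabla_b$, so replacing $g$ by $G$ decreases the term. Therefore
\begin{equation}\label{e:Q}
\E[(1-\Pi_x)g\cdot Lg]\le Q(G)-\kappa\sum_{y\le x-2}D_y,
\end{equation}
where
\[
Q(G)=\E[(1-\Pi_x)G\cdot L_x\Pi_xG]-\frac12\sum_{b=(x-1,i)}\E\big[c_b(\nabla_b(1-\Pi_x)G)^2\big].
\]
Conditionally on the sites to the right of $I_x$, this is a fixed quadratic form on the finite-dimensional space of functions of $I_x$. It does not change when a constant is added to $G$.

\emph{Step 2: conserved quantities.} Let $\psi\in\R^n$. Denote by $Z_-$ and $Z_+$ the sums of $\psi\cdot\xi(y)$ over the $y\in I_x$ with $y<x$ and $y\ge x$, respectively. We show that
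\begin{equation}\label{e:Qlinear}
2Q(Z_-+Z_+)=\sum_\alpha v_\alpha\psi_\alpha^2.
\end{equation}
Put $J_\psi=\psi\cdot J(x-1)$ and $\Gamma=\sum_{b=(x-1,i)}\E[c_b(\nabla_bZ_-)^2]$. Up to an additive constant, $L_xZ_+=J_\psi$. Hence $2Q(Z_-+Z_+)=2\E[Z_-J_\psi]-\Gamma$. Stationarity gives
\[
0=\E[L(Z_-Z_+)]=\E[Z_-J_\psi]-\E[Z_+J_\psi]-\Gamma.
\]
Here we used that the current through the right end of $I_x$ is independent of $Z_-$, and that the current through the left end is independent of $Z_+$. So $2Q(Z_-+Z_+)=\E[(Z_-+Z_+)J_\psi]$. As $J_\psi$ depends only on $I_x$, \eqref{e:orth} yields \eqref{e:Qlinear}.

\emph{Step 3: comparison.} Decompose $G$ by its degree in the cells of $I_x$,
\[
G=G_0+\sum_{y\in I_x}\psi_y\cdot\xi(y)+G_{\ge2}.
\]
Here $G_0$ and the vectors $\psi_y$ are functions of the sites to the right of $I_x$. From the definitions,
\[
\|G-G_0\|^2=\sum_{y\in I_x}p_y,\qquad\|G_{\ge2}\|^2=m_x,\qquad0\le p_x-\|\psi_x\|^2\le m_x.
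\]
An exchange between $y$ and $y+1$ moves a single factor from $y$ to $y+1$, so $\|\psi_{y+1}-\psi_y\|^2\le D_y$ for $y,y+1\in I_x$. Thus the remainder $G'=G-G_0-\sum_{y\in I_x}\psi_x\cdot\xi(y)$ satisfies
\[
m_x\le\|G'\|^2\le K\min\Big\{\sum_{y\in I_x}p_y,\ m_x+\sum_{y\in I_x}D_y\Big\}.
\]
Applying \eqref{e:Qlinear} conditionally, with $\psi=\psi_x$, we get
\[
2Q(G)\le v_n\|\psi_x\|^2+K\|G'\|\big(\|\psi_x\|+\|G'\|\big).
\]
Replacing $v_n\|\psi_x\|^2$ by $v_np_x$ costs at most $|v_n|m_x$. Together with \eqref{e:Q}, this proves the lemma.
\end{proof}

\subsection{A weighted energy estimate}

For $\lambda\in(0,1]$, set
\[
\mathcal P=\sum_xe^{-\lambda x}p_x,\qquad\mathcal M=\sum_xe^{-\lambda x}m_x,\qquad\mathcal D=\sum_xe^{-\lambda x}D_x.
\]

\begin{lem}\label{l:isolated}
For every integer $a\ge1$, $\mathcal M\le K(\mathcal P/a+a\mathcal D)$, with $K$ independent of $a$ and $\lambda$.
\end{lem}

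\begin{proof}
Let $\pi$ be counted in $m_x$, and let $j\in I_x$ be its leftmost site. Choose one factor at site $j$, and let $\pi^y$ be obtained by moving it $y$ steps to the left. Then
\[
\hat g(\pi)^2\le\frac2a\sum_{y=0}^{a-1}\hat g(\pi^y)^2+2a\sum_{y=0}^{a-1}\big(\hat g(\pi^{y+1})-\hat g(\pi^y)\big)^2.
\]
The term $\hat g(\pi^y)^2$ occurs in $p_{j-y}$, and the squared difference occurs in $D_{j-y-1}$. Since $j-y\le x+2r$, their weights in $\mathcal P$ and $\mathcal D$ are at least $e^{-2r}e^{-\lambda x}$.

A given monomial equals $\pi^y$ for at most $K$ triples $(x,\pi,y)$. Indeed, its second factor from the left lies in $I_x$, which leaves at most $4r+1$ values of $x$. Given $x$, the choice of $j\in I_x$ determines $y$ and $\pi$. Summing over $x$ and $\pi$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cone}]
By translation invariance and density, we may take $g$ real, local and depending on the sites $j\geq0$. Evaluate $\mathcal P$, $\mathcal M$ and $\mathcal D$ at $P_tg$. We have
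\[
\sum_xe^{-\lambda x}\|(1-\Pi_x)P_tg\|^2=\frac{\mathcal P}{e^\lambda-1},\qquad\sum_xe^{-\lambda x}\sum_{y\le x-2}D_y\ge\frac{\kappa\mathcal D}\lambda.
\]
The time derivative of $\|(1-\Pi_x)P_tg\|^2$ is bounded by Lemma~\ref{l:flux}. Sum over $x$, and apply the Cauchy--Schwarz inequality and Lemma~\ref{l:isolated}:
\[
\frac1{e^\lambda-1}\frac{d\mathcal P}{dt}\le v_n\mathcal P+\frac{K\mathcal P}{\sqrt a}+K\sqrt{a\mathcal P\mathcal D}-\frac{\kappa\mathcal D}\lambda\le\Big(v_n+\frac K{\sqrt a}+Ka\lambda\Big)\mathcal P.
\]
With $a=\lceil\lambda^{-2/3}\rceil$, this gives $d\mathcal P/dt\le(v_n\lambda+K\lambda^{4/3})\mathcal P$. At time zero, $\mathcal P\le\|g\|^2$. Hence
\[
\sum_{y<-v_nt-u}p_y\le e^{-\lambda(v_nt+u)}\,\mathcal P\le e^{-\lambda u+K\lambda^{4/3}t}\|g\|^2.
\]
For $\lambda=\min\{1,(u/2Kt)^3\}$ the exponent is at most $-\lambda u/2$, which proves the first bound. The second is the first for the spatially reflected gas, whose largest velocity is $-v_1$.
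\end{proof}

\section{Asymptotic decoupling of height functions}\label{s:decoupling}

\subsection{Two-component gases and extreme modes}\label{s:two}

The sound cone of a point on the line $j=v_nt$ lies to the right of that line. The cone of a point on $j=v_1t$ lies to the left of that line. For $t\geq0$ these regions meet only near the origin, where we separate them using Proposition~\ref{p:slow}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $X$ and $Y$ be test functions of $\hh_n$ and $\hh_1$. Let $0=t_0<\dots<t_N\le KT$, with $N\geq1$ fixed, include all times involved. Call a quantity \emph{negligible} if it decays faster than every power of $T$.

\emph{Step 1: separating the lines.} Choose $\varepsilon\in(0,\frac14)$ with $\frac34(\frac34+\varepsilon)<\theta$. Put $s=T^{3/4+\varepsilon}$ and $z_\alpha=(\lfloor v_\alpha s\rfloor,s)$. By \eqref{e:cocycle} and Proposition~\ref{p:slow},
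\[
\|U_{z_n}X-X\|^2+\|U_{z_1}Y-Y\|^2\le Ks^{3/4}T^{-\theta}\to0.
\]
Hence $\Cov(X,Y)=\Cov(U_dX,Y)+o(1)$, where $d=\lfloor v_ns\rfloor-\lfloor v_1s\rfloor$ is positive and of order $T^{3/4+\varepsilon}$.

\emph{Step 2: from heights to configurations.} Let $a=\lceil T^3\rceil$. For $|j|,t\le KT$, write
\[
h_n(j,t)=\frac1a\sum_{y=0}^{a-1}U_yh_n(j,t)+\frac1a\sum_{y=0}^{a-1}\big(h_n(j,t)-h_n(j+y,t)\big)+\frac1a\sum_{y=0}^{a-1}h_n(y,0).
\]
Spatial averages of $J_n$, $\xi_n$ and $M_n(\cdot,t)$ over $a$ sites have norms at most $K/\sqrt a$, $K/\sqrt a$ and $K\sqrt{t/a}$. So the first term has norm at most $KT/\sqrt a\to0$, and we discard it. The second term depends on $\sigma_t$ to the right of $j$, and the third on $\sigma_0$ to the right of $0$. We round both to integers, which changes $X$ by $o(1)$. Each then takes at most $KT^3$ values. We treat $h_1$ in the same way, averaging to the left.

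Recall that $\ell_1,\ell_n=o(d)$. Up to $o(1)$ in $L^2$, the variables $U_dX$ and $Y$ are now linear combinations, with bounded coefficients, of polynomially many products
\[
\prod_{l=0}^Nf_l(\sigma_{t_l})\qquad\text{and}\qquad\prod_{l=0}^Ng_l(\sigma_{t_l}),
\]
respectively. The $f_l$ and $g_l$ are indicator functions. The function $f_l$ depends on the sites $j\ge v_nt_l+2d/3$, and $g_l$ on the sites $j\le v_1t_l+d/3$. It suffices to show that the covariance of two such products is negligible, uniformly in their choice.

\emph{Step 3: factorisation.} For $t\in[0,t_N]$, let $F_t$, $G_t$ and $B_t$ be the conditional expectations, given $\sigma_t$, of
\[
\prod_{t_l\ge t}f_l(\sigma_{t_l}),\qquad\prod_{t_l\ge t}g_l(\sigma_{t_l}),\qquad\prod_{t_l\ge t}(f_lg_l)(\sigma_{t_l}).
\]
They are computed backwards in time, by applying the semigroup and multiplying by the appropriate indicator at each $t_l$. Apply Theorem~\ref{t:cone} with $u=d/(15N)$ on each of the $N$ time intervals. As $u^4/T^3\geq\kappa T^{4\varepsilon}$, the errors are negligible. Thus, uniformly in $t$, the functions $F_t$ and $G_t$ are at negligible $L^2$ distance from
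\[
\tilde F_t=\E[F_t\mid\text{sites }j\ge v_nt+3d/5],\qquad\tilde G_t=\E[G_t\mid\text{sites }j\le v_1t+2d/5].
\]
Since $t\ge0$, these half-lines are at distance at least $d/5$. In the graphical construction, their domains of dependence over a time $\delta\le1$ stay on opposite sides of the midpoint, except with probability $Ke^{-\kappa d}$. Hence
\[
\sup_\sigma\big|P_\delta(\tilde F_t\tilde G_t)-P_\delta\tilde F_t\cdot P_\delta\tilde G_t\big|\le Ke^{-\kappa d}.
\]
All these functions are bounded by $1$, and $P_\delta$ is a contraction on $L^2(\mu)$. So $\|P_\delta(F_tG_t)-P_\delta F_t\cdot P_\delta G_t\|$ is negligible.

Now go from $t_N$ down to $0$ in $O(T)$ steps of length at most $1$, stopping at every $t_l$. The norm $\|B_t-F_tG_t\|$ is zero at $t_N$ and grows by a negligible amount in each step. Thus $\E[B_0]-\E[\tilde F_0\tilde G_0]$ is negligible. Under (P), $\tilde F_0$ and $\tilde G_0$ are independent, so $\E[\tilde F_0\tilde G_0]=\E[F_0]\,\E[G_0]$.
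\end{proof}

\subsection{Any number of components}\label{s:many}

A shift along one characteristic leaves that mode almost unchanged and translates all the others in space. The next proposition turns this symmetry into independence. It holds for any space-time stationary process. For a vector $z=z(T)$, call a uniformly bounded family $X=X(T)$ of real random variables \emph{$z$-invariant} if $\|U_zX-X\|\to0$.

\begin{prop}\label{p:joining}
Let $\fg^T$ converge in finite-dimensional distributions to a mixing field $\fg$. For $\beta=1,\dots,m$, suppose that $U_{z_\beta}\fg^T-\sT_{a_\beta}\fg^T\to0$ pointwise in probability, with constants $a_\beta\ne0$, and that $X_\beta$ is $z_\beta$-invariant. Then $\Cov(F(\fg^T),X_1\cdots X_m)\to0$ for every test function $F$.
\end{prop}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. We may assume that $\E[F(\fg)]=0$ and $|F|,|X_\beta|\le1$. Write $U=U_{z_m}$ and $Z=F(\fg^T)X_1\cdots X_{m-1}$. For fixed $N$, stationarity and the invariance of $X_m$ give
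\[
\E[ZX_m]=\E\Big[X_m\,\frac1N\sum_{l=1}^NU^lZ\Big]+o(1).
\]
By the Cauchy--Schwarz inequality,
\[
\E[ZX_m]^2\le\frac1{N^2}\sum_{l,l'=1}^N\E\big[Z\,U^{|l-l'|}Z\big]+o(1).
\]
Up to $o(1)$ in $L^2$, the product $Z\,U^lZ$ equals $F(\fg^T)F(\sT_{la_m}\fg^T)\prod_{\beta<m}X_\beta\,U^lX_\beta$. The first two factors form a test function. Each $X_\beta\,U^lX_\beta$ is $z_\beta$-invariant, because shifts commute. The induction hypothesis yields
\[
\limsup_{T\to\infty}\big|\E[Z\,U^lZ]\big|\le\big|\E[F(\fg)F(\sT_{la_m}\fg)]\big|.
\]
The right hand side tends to zero as $l\to\infty$. Let $T\to\infty$ and then $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mixing}]
We begin with (b). Passing to subsequences, we may assume that the order of $\ell_1,\dots,\ell_n$ does not depend on $T$. Let $\ell_\alpha$ be the smallest, and put $z_\beta=(\lfloor v_\beta\ell_\alpha\rfloor,\ell_\alpha)$. By \eqref{e:cocycle} and Proposition~\ref{p:slow}, $U_{z_\beta}\hh_\beta-\hh_\beta\to0$ pointwise in $L^2$ for every $\beta$. So every test function of $\hh_\beta$ is $z_\beta$-invariant.

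The difference $z_\beta-z_\alpha$ is a spatial shift by $(v_\beta-v_\alpha)\ell_\alpha+O(1)$. Therefore the increment field $\fg^T$ of $\hh_\alpha$ satisfies the hypothesis of Proposition~\ref{p:joining} with $a_\beta=v_\beta-v_\alpha$, $\beta\neq\alpha$. This splits off the factor $F_\alpha(\hh_\alpha)$, and we repeat the argument with the remaining modes.

For (a), the profile of mode $\beta$ at one time converges to a two-sided Brownian motion, by the central limit theorem for mixing sequences. Its increments are mixing. The same argument, with both times in $\fg^T$ set to $\tau_\beta$, splits off the modes $\beta\neq\alpha$ one by one.
\end{proof}

\subsection{The multi-species ASEP}\label{s:ASEP}

We use two known facts about the directed landscape $\cL$ of~\cite{DOV22}.
\begin{itemize}
\item[(i)] \cite[Theorem~2.10]{ACH24b} Fix one density $\varrho_\alpha$ and finitely many deterministic initial conditions, started at fixed rescaled times $\tau$. Let each be either a step centred at $p_\alpha(w,\tau)$, or a profile whose rescaling is bounded above by $K(1+|\cdot|)$ and converges locally uniformly to a continuous $f$. Then the rescaled heights converge jointly, at finitely many later times and locally uniformly in space, to $\cL(w,\tau;\cdot,\cdot)$ and $\sup_y\{f(y)+\cL(y,\tau;\cdot,\cdot)\}$ respectively, with one and the same $\cL$.
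\item[(ii)] \cite[Proposition~3.3]{HP24} On bounded time intervals, $\cL$ is mixing under spatial translations.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{t:ASEP}]
(a) The shifts now act on the Poisson clocks. Let $z_\alpha=(\lfloor v_\alpha T^{2/3}\rfloor,T^{2/3})$. We first show, by the argument of~\cite{CFP12}, that
\begin{equation}\label{e:slowASEP}
U_{z_\alpha}\cL^T_\alpha-\cL^T_\alpha\to0\quad\text{pointwise in probability}.
\end{equation}
The basic coupling preserves the order of height functions, and every profile satisfies $h\le h(y)+|\cdot-y|$. Hence $H$ is subadditive and $H_\alpha$ is superadditive. With $p=p_\alpha(w,\tau)$, $p'=p_\alpha(w',\tau')$, $\tau<\tau'$ and $z=z_\alpha$,
\begin{align*}
H_\alpha(p;p'+z)&\ge H_\alpha(p;p')+H_\alpha(p';p'+z),\\
H_\alpha(p;p'+z)&\ge H_\alpha(p+z;p'+z)+H_\alpha(p;p+z).
\end{align*}
By (i), the last term in each line is of order $T^{2/9-1/3}$. The other three terms have the same limit law; for $H_\alpha(p;p'+z)$, apply (i) with $T+T^{2/3}/(\tau'-\tau)$ in place of $T$. If $A_T\ge B_T$ and both converge to the same law, then $\E[\arctan A_T-\arctan B_T]\to0$, so $A_T-B_T\to0$ in probability. This proves \eqref{e:slowASEP}.

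Since $H$ is $1$-Lipschitz in both spatial variables, rounding is harmless. By \eqref{e:slowASEP}, (i) and (ii), Proposition~\ref{p:joining} applies to $\fg^T=\cL^T_\alpha$ with $a_\beta=(v_\beta-v_\alpha)/(2\chi_\alpha^{1/3})$. Splitting off one $\alpha$ at a time proves (a).

(b) Along any subsequence, we can pass to a further subsequence and use Skorokhod's representation for the initial profiles and their linear bounds. So we may assume that the profiles are deterministic. Take a joint subsequential limit of the heights and of the $\cL^T_\alpha$ at rational arguments. By (i), the limit of height $\alpha$ is the stated function of $\cL_\alpha$. By (a), the $\cL_\alpha$ are independent.

(c) Merging the first $\alpha$ classes gives a stationary ASEP with Bernoulli measure of density $\varrho_\alpha$, and these processes evolve under the basic coupling~\cite{Mar20}. Each satisfies (P) with one component, hence Proposition~\ref{p:slow}. The proof of Theorem~\ref{t:mixing}(a) uses only this, joint stationarity and the central limit theorem for each mode. So the initial random walk profiles converge to independent Brownian motions, and (b) applies.
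\end{proof}

\section{Two-point function}\label{s:S}

\subsection{Weak decay of mixed correlations}

\begin{proof}[Proof of Theorem~\ref{t:S}(a)]
By mixing, $\|\sum_ja_j\xi_\gamma(j,t)\|^2\le K\sum_ja_j^2$. By duality,
\begin{equation}\label{e:bessel}
\sum_j\E[X\xi_\gamma(j,t)]^2\le K\|X\|^2\qquad\text{for all }X\in L^2.
\end{equation}
Let $c(y,t)=\sum_j\phi(j/\ell)S^\#_{\alpha,\beta}(y+j,t)$. It equals $\E[X\xi_\beta(-y,0)]$ with $X=\sum_j\phi(j/\ell)\xi_\alpha(j,t)$. So \eqref{e:bessel} gives
\[
\sum_yc(y,t)^2\le K\ell,\qquad\sum_y\big(c(y+1,t)-c(y,t)\big)^2\le K/\ell.
\]
Put $x_\gamma=\lfloor v_\gamma\ell\rfloor$ and $d=x_\alpha-x_\beta$, so that $|d|$ is of order $\ell$. The discrete Sobolev inequality on consecutive intervals of length $|d|$ yields
\begin{equation}\label{e:sample}
\sum_{l\in\Z}c(y+ld,t)^2\le K\qquad\text{for all }y,t.
\end{equation}
Next, $\xi_\alpha(j+x_\alpha,t+\ell)-\xi_\alpha(j,t)=(U_{(j-1,t)}-U_{(j,t)})h_\alpha(x_\alpha,\ell)$. Summation by parts, \eqref{e:bessel} and Proposition~\ref{p:slow} give
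\[
\sup_{y,t}|c(y+x_\alpha,t+\ell)-c(y,t)|\le K\ell^{-1/2}\|h_\alpha(x_\alpha,\ell)\|\to0.
\]
Moving $\xi_\beta$ backwards along its characteristic instead gives the same statement with $x_\beta$. Hence $\sup_{y,t}|c(y+d,t)-c(y,t)|\to0$. By \eqref{e:sample}, $\limsup_{\ell}\sup_{y,t}c(y,t)^2\le K/N$ for every $N$.
\end{proof}

\subsection{Square summability}

\begin{proof}[Proof of Theorem~\ref{t:S}(b)]
Fix $k$. By Bochner's theorem,
\[
\hat S_{\alpha,\beta}(k,t):=\langle\xi_\alpha(0,t),\xi_\beta(0,0)\rangle_k=\int e^{\ii ut}\,\nu_{\alpha,\beta}(du).
\]
The $\nu_{\alpha,\alpha}$ are probability measures, and $|\nu_{\alpha,\beta}|(I)^2\le\nu_{\alpha,\alpha}(I)\,\nu_{\beta,\beta}(I)$ for every interval $I$. Partition $\R$ into intervals $I$ of length $1/T$. Bound the indicator of $[0,T]$ by $K(\sin(t/2T)/(t/2T))^2$, whose Fourier transform is at most $KT$ and is supported in $[-1/T,1/T]$. This gives
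\begin{equation}\label{e:fejer}
\begin{aligned}
\int_0^T|\hat S_{\alpha,\beta}(k,t)|^2dt&\le KT\sum_I\nu_{\alpha,\alpha}(I)\nu_{\beta,\beta}(I)\\
&\le KT\sup_I\min\{\nu_{\alpha,\alpha}(I),\nu_{\beta,\beta}(I)\}.
\end{aligned}
\end{equation}
We claim that the supremum is at most $K/(T|k|)$. This is trivial for $|k|\le K_0/T$, where $K_0$ is a large constant.

Let $K_0/T\le|k|\le1$. Apply \eqref{e:duhamel} with $s=T$ and $\omega$ the centre of $I$. The square of its left hand side equals
\[
\int(u-\omega_\alpha)^2\,\Big|\int_0^Te^{\ii(u-\omega)t}dt\Big|^2\,\nu_{\alpha,\alpha}(du).
\]
For $u\in I$, the inner integral has modulus at least $T/2$. By Lemma~\ref{l:W},
\[
{\rm dist}(I,\omega_\alpha)^2\,\nu_{\alpha,\alpha}(I)\le K|k|/T,
\]
and likewise for $\beta$. Since $|\omega_\alpha-\omega_\beta|\ge\kappa|k|$, the interval $I$ is at distance at least $\kappa|k|/4$ from one of the two frequencies. The claim follows in this range.

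For $|k|\ge1$, note that $(e^{-\ii k}-1)\xi_\alpha(0)=\xi_\alpha(1)-\xi_\alpha(0)$ is a finite sum of terms $\nabla_bf$. By \eqref{e:grad}, $\cI(\xi_\alpha(0))^2\le KT$, so $\nu_{\alpha,\alpha}(I)\le K/T$. This completes the proof of the claim.

Thus \eqref{e:fejer} is at most $K\min\{T,1/|k|\}$. Integrating over $k$ and using Parseval's identity proves the upper bound. For the lower bound, \eqref{e:duhamel} with $\omega=\omega_\alpha$ and Lemma~\ref{l:W} give $|\hat S_{\alpha,\alpha}(k,t)-e^{\ii\omega_\alpha t}|\le K|k|t^{3/4}$ for $t\ge1$. Hence $\sum_jS^\#_{\alpha,\alpha}(j,t)^2\ge\kappa t^{-3/4}$.
\end{proof}

\begin{remark}
Both proofs use only joint stationarity and estimates on single modes. So Theorem~\ref{t:S} also holds for the normalised merged processes of the stationary $n$-species ASEP. There, $\nu_{\alpha,\beta}$ is defined for almost every $k$ by disintegrating the space-time spectral measure.
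\end{remark}

\appendix

\section{Current fluctuations for regenerative measures}\label{s:BG}

Assume (R). Let $\mathcal H$ be the Hilbert space obtained from the real local functions with the scalar product $\sum_j\Cov(U_jf,g)$. Its norm is $\|\cdot\|_0$ on centred functions, and translations act trivially on it.

A \emph{block} is a word $\mathsf u=\mathsf w\mathsf x\mathsf w$. Let $N(\mathsf u)\in\Z^n$ count its particles by type. For any word $\mathsf u$, let $\Phi_{\mathsf u}$ be the indicator that it occurs at a fixed place, divided by its probability. By regeneration, the conditional law outside a block is the same for all blocks of a given length. Let $\mathcal G$ be the span of the differences $\Phi_{\mathsf u}-\Phi_{\mathsf u'}$, over blocks of equal length with $N(\mathsf u)=N(\mathsf u')$.

\begin{lem}\label{l:closed}
Every $\psi\in\mathcal H$ orthogonal to $\mathcal G$ is a linear combination of $\eta_1(0),\dots,\eta_n(0)$.
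\end{lem}

\begin{proof}
Let $\Lambda$ denote the scalar product with $\psi$. We first note that for local $f,g$,
\begin{equation}\label{e:cluster}
\lim_{x\to\infty}\Lambda(f\,U_xg)=\Lambda(f)\,\E[g]+\Lambda(g)\,\E[f].
\end{equation}
It suffices to consider centred $f,g$. The covariance of $f\,U_xg$ with its translate by $y$ is $O(e^{-\kappa|y|})$, uniformly in $x$; for $|y|\le2x$ one splits off the leftmost factor. So $f\,U_xg$ is bounded in $\mathcal H$. Its scalar product with any local function tends to zero, by splitting each three-point correlation at its largest gap. Thus it converges weakly to zero, which proves \eqref{e:cluster}.

Let $(\mathsf u_1,\mathsf u_1')$ and $(\mathsf u_2,\mathsf u_2')$ be pairs of blocks, of equal length within each pair, with $N(\mathsf u_1)-N(\mathsf u_1')=N(\mathsf u_2)-N(\mathsf u_2')$. Summing over the word between the two blocks and using regeneration, we see that
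\[
\Phi_{\mathsf u_1}U_x\Phi_{\mathsf u_2'}-\Phi_{\mathsf u_1'}U_x\Phi_{\mathsf u_2}\in\mathcal G
\]
for large $x$. By \eqref{e:cluster}, $\Lambda(\Phi_{\mathsf u}-\Phi_{\mathsf u'})$ therefore depends only on $N(\mathsf u)-N(\mathsf u')$, for blocks of equal length. This dependence is additive on $\Z^n$, hence linear. The scalar product of $\eta_\alpha(0)$ with $\Phi_{\mathsf u}-\Phi_{\mathsf u'}$ is $N_\alpha(\mathsf u)-N_\alpha(\mathsf u')$. After subtracting a combination of the $\eta_\alpha(0)$ from $\psi$, we may thus assume that $\Lambda(\Phi_{\mathsf u})$ depends only on the length of the block.

Let $\Phi^-$ and $\Phi^+$ be copies of $\Phi_{\mathsf w}$ placed to the left and right of the support of a local $f$. Expanding in blocks gives $\Lambda(\Phi^-f\Phi^+)=\gamma\,\E[\Phi^-f\Phi^+]$, with $\gamma$ independent of $f$. Send the two copies to infinity, one after the other, and use \eqref{e:cluster}. The case $f=1$ shows that $\gamma\to2\Lambda(\Phi_{\mathsf w})$. For centred $f$ we then get $\Lambda(f)=0$. Hence $\psi=0$.
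\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:slow} under {\rm(R)}]
Let $\delta>0$. By \eqref{e:orth} and Lemma~\ref{l:closed}, there is $g\in\mathcal G$ with $\|W_\alpha-g\|_0<\delta$. By continuity, $\|W_\alpha-g\|_k<\delta$ for small $|k|$.

Two blocks with equal length and particle numbers are connected by exchanges inside their middle parts. If $\mathsf u'$ arises from $\mathsf u$ by one such exchange $b$, then
\[
\big|\E[(\Phi_{\mathsf u'}-\Phi_{\mathsf u})f]\big|^2\le\E[\Phi_{\mathsf u}|\nabla_bf|^2]\le K\,\E[(\Phi_{\mathsf u}+\Phi_{\mathsf u'})\,c_b|\nabla_bf|^2].
\]
Here we used the equality of the outside laws and $c_b(\sigma)+c_b(\sigma^b)\ge\kappa$. So Lemma~\ref{l:KV} applies to $N^{-1/2}\sum_{j=1}^Ne^{\ii kj}U_jg$, with $B$ depending only on $g$. It follows that $\cI(W_\alpha)\le\delta s+K_\delta\sqrt s$ for small $|k|$.

By \eqref{e:hk}, for large $s$, $\|h_\alpha(v_\alpha s,s)\|_k$ is at most $K\delta s$ for $|k|\le1/(\delta s)$, and at most $K/|k|$ for all $k$. Integration gives $\|h_\alpha(v_\alpha s,s)\|^2\le K\delta s$.
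\end{proof}

\section{The stationary measures of the AHR model}\label{s:AHR}

The AHR model has the exchanges $+0\to0+$, $0-\to-0$, $+-\to-+$ and $-+\to+-$, with rates $a_+>0$, $a_->0$, $1$ and $q\in[0,1)$. On a ring with at least one hole, its stationary weights are traces of products of matrices $\mathsf D$, $\mathsf E$ and $|V\rangle\langle W|$, standing for $+$, $-$ and $0$~\cite{FSS13,RSS00}. They satisfy
\[
\mathsf{DE}-q\mathsf{ED}=\mathsf D+\mathsf E,\qquad a_+\mathsf D|V\rangle=|V\rangle,\qquad a_-\langle W|\mathsf E=\langle W|.
\]
The weight is thus a product of positive weights of the stretches between consecutive holes. By the relations, the largest weight of a stretch grows by a factor of at most $\max\{2/(1-q),1/a_+,1/a_-\}$ per site.

Choose positive fugacities for $+$ and $-$ in the interior of the domain in which these weights are summable, and normalise. This defines a law on stretches whose length has exponential tails. Let $\mu$ be the stationary renewal measure formed by independent stretches separated by holes. By the renewal theorem, $\mu$ is a local limit of stationary measures on rings, so it is stationary. It charges every word, regenerates at $\mathsf w=0$, and is exponentially mixing, because the renewal law is aperiodic with exponential tails. Hence (R) holds, and Theorems~\ref{t:S}(a) and~\ref{t:mixing} apply whenever the two velocities differ.

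\end{document}
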